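\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\iso}[1]{\langle #1\rangle_{\simeq}}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

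\begin{document}

\title[A space determined by its finite-dimensional subspaces]{A non-Hilbertian Banach space determined by its finite-dimensional subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Banach space, not isomorphic to a Hilbert space, which is isomorphic to every separable Banach space having the same finite-dimensional subspaces. This disproves a conjecture made by Johnson, Lindenstrauss and Schechtman in 1996. We obtain continuum many such spaces. Their isomorphism classes are $G_{\delta\sigma}$-complete, so they lie at the lowest level of the Borel hierarchy available to a non-Hilbertian space.
\end{abstract}

\maketitle

\section{Introduction}

Two Banach spaces are said to have \textit{the same finite-dimensional subspaces} if each one is crudely finitely representable in the other. By a theorem of M. Ribe \cite{ribe}, this happens whenever they are uniformly homeomorphic. In general it is far from implying that they are isomorphic, as $\ell_p$ and $L_p$ show for $p\neq 2$. The classical exception is $\ell_2$: by S. Kwapie\'n's theorem \cite{kwa}, a space which is crudely finitely representable in $\ell_2$ is isomorphic to a Hilbert space.

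W. B. Johnson, J. Lindenstrauss and G. Schechtman \cite{jls} called a separable space $X$ \textit{determined by its finite-dimensional subspaces} if it is isomorphic to every separable space with the same finite-dimensional subspaces. They showed that such a space has to be close to $\ell_2$ in terms of type and cotype, and they found non-Hilbertian spaces determined by a finer local invariant, their pavings. They conjectured that $\ell_2$ is, up to isomorphism, the only infinite-dimensional space determined by its finite-dimensional subspaces \cite[Section 7]{jls}.

This conjecture is closely related to the descriptive set theory of Banach spaces. In B. Bossard's coding \cite{bos} every isomorphism class is analytic, and many of them, like that of $c_0$ \cite{kur}, are not Borel (see also \cite{smi} for recent work). G. Godefroy and J. Saint-Raymond \cite{gsr} began the study of the exact complexity of the Borel ones. M. C\'uth, M. Dole\v{z}al, M. Doucha and O. Kurka, working in the Polish space of norms $\cB$ that they introduced in \cite{cddk1}, proved in \cite{cddk2} that only $\ell_2$ has an $F_\sigma$ isomorphism class. They proposed this as a route to the conjecture, asking whether every space determined by its finite-dimensional subspaces has an $F_\sigma$ isomorphism class.

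Our main result, Theorem \ref{main}, is that the conjecture is false: \textit{there are continuum many pairwise non-isomorphic, non-Hilbertian spaces which are determined by their finite-dimensional subspaces}. In particular, the question from \cite{cddk2} has a negative answer.

One step of our proof is phrased using a method of G. L\'opez-P\'erez, E. Mart\'inez Va\~n\'o and A. Rueda Zoca \cite[Section 4]{lmr}. To compute the complexity of the diameter two properties, they represent the dual balls of all the spaces coded in $\cB$ inside one compact cube, prove that the resulting relation is closed, and then eliminate the functionals by projecting along the cube. After the preliminaries of Section \ref{section:background}, we apply this method in Section \ref{section:local} to operators and Hilbertian seminorms. It shows that a separable space which is crudely finitely representable in a suitable asymptotically Hilbertian space $Z$ embeds into $Z\oplus\ell_2$. This is the counterpart in $\cB$ of the known splitting of the ultrapowers of such spaces, which was exploited in \cite{jls}, and it turns the conjecture into a problem about operators.

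In Section \ref{section:rigid} we solve that problem for a class of spaces which we call column rigid. Their basis is divided into infinitely many columns, each spanning a copy of $\ell_2$, and they admit few operators along sequences which leave every column. The second feature forces a space with the same finite-dimensional subspaces to differ from the given one by a Hilbertian summand only. The first one allows it to absorb that summand.

Section \ref{section:construction} contains the construction of a column rigid space. The closest earlier example is the weak Hilbert space with few symmetries of S. A. Argyros, K. Beanland and Th. Raikoftsalis \cite{abr}, a Hilbert-like version of W. T. Gowers' solution to the hyperplane problem \cite{gow}. We use the standard tools of that area: modified and mixed Tsirelson norms and special averages \cite{joh,ad,adkm}, the coding of \cite{mr,gm1}, ground sets \cite{at}, and the treatment of operators with zero diagonal from \cite{gm2}. Spaces with few operators which absorb a copy of $\ell_p$ were built, for another purpose, in \cite{ar}. What we need is to have infinitely many Hilbertian columns, rigidity across them and asymptotically Hilbertian behaviour in a single space. All the required estimates are proved below.

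In Section \ref{section:complexity} we show that the isomorphism classes of our spaces are $G_{\delta\sigma}$-complete and that no isomorphism class is $G_\delta$. We end with some questions.

\section{Background and notation}\label{section:background}

All spaces are real and all operators are bounded and linear. We write $X\simeq Y$ if $X$ and $Y$ are isomorphic, and we call $X$ \textit{Hilbertian} if it is isomorphic to a Hilbert space. We put $\N=\{1,2,\ldots\}$. For non-empty finite sets, $A<B$ means $\max A<\min B$. We refer to \cite{ak} and \cite{kech} for standard facts about Banach spaces and descriptive set theory.

\subsection{The space of norms}

Let $V\subset c_{00}$ be the set of finitely supported rational sequences. We identify $\R^m$ with the first $m$ coordinates of $c_{00}$ and put $V_m=V\cap\R^m$. The set $\cB$ of all norms on $c_{00}$, with the topology of pointwise convergence on $V$, is a Polish space \cite{cddk1}. The completion of $(c_{00},\mu)$ is denoted by $X_\mu$. Every separable infinite-dimensional Banach space $X$ is isometric to some $X_\mu$, and its \textit{isomorphism class} is
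$$\iso{X}=\{\mu\in\cB: X_\mu\simeq X\}.$$
A convergent sequence in $\cB$ is equicontinuous on each $\R^m$, so it converges uniformly on bounded subsets of $\R^m$.

\subsection{Finite representability and Hilbertian tails}

A space $Y$ is \textit{crudely finitely representable} in $Z$ if there is $\lambda\geq1$ such that every finite-dimensional subspace $E\subset Y$ admits an operator $J:E\to Z$ with $\norm{x}\leq\norm{Jx}\leq\lambda\norm{x}$ for $x\in E$.

If $X$ has a normalized $1$-unconditional basis $(e_t)_{t\in\N}$ and $A\subset\N$, we denote by $P_A$ the coordinate projection associated with $A$ and by $X_A$ its range. The following is a version, adapted to a basis, of the usual notion of an asymptotically Hilbertian space.

\begin{definition}\label{deftails}
A normalized $1$-unconditional basis of $X$ has \textit{Hilbertian tails} if for every $m\in\N$ there is $N(m)\in\N$ such that every subspace of $X_{\{t>N(m)\}}$ of dimension at most $m$ has a Euclidean norm $|\cdot|$ with $\norm{x}\leq|x|\leq2\norm{x}$.
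\end{definition}

Such a space is reflexive. Indeed, the finite-codimensional subspaces of $\ell_1$ and $c_0$ contain uniform copies of all the spaces $\ell_1^m$ and $\ell_\infty^m$, respectively. So $X$ contains neither $\ell_1$ nor $c_0$, and James' theorem on unconditional bases applies. In particular, normalized block sequences in $X$ are weakly null.

\subsection{Schreier families}

We use the modified form of the Schreier families (see \cite{adkm}). The family $\cS_0$ consists of the subsets of $\N$ with at most one element. The family $\cS_{n+1}$ consists of the empty set and the non-empty sets $F$ which are unions of at most $\min F$ members of $\cS_n$. Clearly $\cS_n\subset\cS_{n+1}$, and the next three properties follow directly by induction on $n$:
\begin{enumerate}
\item[(S1)] Every subset of a member of $\cS_n$ belongs to $\cS_n$.
\item[(S2)] If $F\in\cS_n$ and $\phi:F\to\N$ satisfies $\phi(t)\geq t$ for all $t$, then $\phi(F)\in\cS_n$.
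\item[(S3)] If $F_1,\ldots,F_d\in\cS_m$ are non-empty and pairwise disjoint, and the set of their minima belongs to $\cS_n$, then $\bigcup_iF_i\in\cS_{n+m}$.
\end{enumerate}

\begin{definition}
Let $I_1<I_2<\cdots$ be finite intervals of $\N$, $n\geq1$ and $\eps>0$. An \textit{$(n,\eps)$-average} for $(I_k)$ is a finite family $(a_k)_{k\in F}$ of positive numbers with sum $1$ such that:
\begin{enumerate}
\item $\{\min I_k:k\in F\}\in\cS_n$;
\item $\sum_{k\in G}a_k<\eps$ whenever $G\subset F$ and $\{\max I_k:k\in G\}\in\cS_{n-1}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{averages}
For all $(I_k)$, $n$ and $\eps$ there are $(n,\eps)$-averages with $\min F$ arbitrarily large.
\end{lemma}

\begin{proof}
Fix an integer $d>2/\eps$, as large as we wish, and note that $\min I_k\geq k$. For $n=1$, take $a_k=1/d$ on a set $F$ of $d$ elements with $\min F\geq d$.

Assume the result for $n$. Choose successively $(n,\eps_i)$-averages $(a_k^i)_{k\in F_i}$, $1\leq i\leq d$, with $\min F_1\geq d$ and $F_1<\cdots<F_d$, where
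$$\eps_1=1,\qquad \eps_{i+1}=\frac{1}{dt_i},\qquad t_i=\max I_{\max F_i}.$$
Put $F=\bigcup_iF_i$ and $a_k=a_k^i/d$ for $k\in F_i$. Then $\{\min I_k:k\in F\}\in\cS_{n+1}$. Suppose that $G\subset F$, that $\{\max I_k:k\in G\}\in\cS_n$ and that $\min G\in F_{i_0}$. The set $\{\max I_k:k\in G\}$ is a union of at most $t_{i_0}$ members of $\cS_{n-1}$. Hence $\sum_{k\in G\cap F_i}a_k^i\leq t_{i_0}\eps_i\leq1/d$ for $i>i_0$, and so $\sum_{k\in G}a_k\leq2/d<\eps$.
\end{proof}

\section{Description of finite representability in \texorpdfstring{$\cB$}{B}}\label{section:local}

In this section $X$ has a basis with Hilbertian tails and $Z$ is an infinite-dimensional closed subspace of $X$. We put $\Pi_m=P_{\{1,\ldots,N(m)\}}$.

In \cite[Lemma 4.1]{lmr} a functional in the dual ball of $X_\mu$ is written as $v\mapsto\mu(v)g(v)$, with $g\in[-1,1]^V$. We write operators into $Z$ and Hilbertian seminorms in the same way, using the compact space
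$$\Omega=(B_Z,w)^V\times\bigl([0,2]^V\bigr)^{\N}.$$
A lower estimate for the norm is not preserved by weak limits. For this reason we only record the first $N(m)$ coordinates of the operator, and we account for the remaining ones with a Hilbertian seminorm. Precisely, let $\cK$ be the set of all $(\mu,g,(\eta_m))\in\cB\times\Omega$ such that, for every $m$:
\begin{enumerate}
\item[(K1)] the map $v\mapsto\mu(v)g(v)$ is $\Q$-linear on $V$;
\item[(K2)] the map $v\mapsto\mu(v)\eta_m(v)$ is a seminorm on the rational space $V_m$ and satisfies the parallelogram law there;
\item[(K3)] $\norm{\Pi_mg(v)}+\eta_m(v)\geq1$ for every $v\in V_m\setminus\{0\}$.
\end{enumerate}

\begin{lemma}\label{closed}
The projection $\mathcal E$ of $\cK$ on $\cB$ is closed. Moreover:
\begin{enumerate}
\item If $J:c_{00}\to Z$ is linear and injective, then the norm $\norm{J(\cdot)}$ belongs to $\mathcal E$.
\item If $\mu\in\mathcal E$, there are operators $T:X_\mu\to Z$ and $R:X_\mu\to\ell_2$ such that $\norm{x}\leq\norm{Tx}+\norm{Rx}$ for all $x\in X_\mu$.
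\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $v$, the vector $\mu(v)g(v)$ is a weakly continuous function on $\cB\times\Omega$. The numbers $\mu(v)\eta_m(v)$ and $\norm{\Pi_mg(v)}$ are also continuous, the latter because $\Pi_m$ has finite rank. Thus $\cK$ is closed, and so is $\mathcal E$ by the compactness of $\Omega$.

(1) Put $\mu=\norm{J(\cdot)}$ and let $|\cdot|_m$ be the Euclidean norm on $(\Id-\Pi_m)J(\R^m)$ given by Definition \ref{deftails}. Define
$$g(v)=\frac{Jv}{\mu(v)}\quad(v\in V\setminus\{0\}),\qquad
\eta_m(v)=\frac{|(\Id-\Pi_m)Jv|_m}{\mu(v)}\quad(v\in V_m\setminus\{0\}),$$
and let these functions vanish elsewhere. Then $(\mu,g,(\eta_m))\in\cK$.

(2) Take $(\mu,g,(\eta_m))\in\cK$. By (K1), the map $\mu g$ extends to an operator $T:X_\mu\to Z$ of norm at most $1$. Let $\eta$ be a cluster point of $(\eta_m)$ in $[0,2]^V$. By (K2), $\mu\eta$ extends to a continuous seminorm on $X_\mu$ satisfying the parallelogram law. This seminorm has the form $\norm{R(\cdot)}$ for an operator $R:X_\mu\to\ell_2$. By (K3) we have $\mu(v)\leq\norm{Tv}+\norm{Rv}$ for $v\in V$, and $V$ is dense in $X_\mu$.
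\end{proof}

\begin{proposition}\label{localglobal}
If a separable infinite-dimensional Banach space $Y$ is crudely finitely representable in $Z$, then $Y$ embeds isomorphically into $Z\oplus\ell_2$.
\end{proposition}

\begin{proof}
We may assume that $Y=X_\mu$. There are $\lambda\geq1$ and linear maps $J_n:\R^n\to Z$ with $\mu\leq\norm{J_n(\cdot)}\leq\lambda\mu$ on $\R^n$. Extend each $J_n$ to an injective linear map from $c_{00}$ to $Z$, and put $\mu_n=\norm{J_n(\cdot)}\in\mathcal E$. A subsequence of $(\mu_n)$ converges pointwise on $V$. Its limit lies between $\mu$ and $\lambda\mu$, so it extends to a norm $\nu\in\cB$ equivalent to $\mu$. Since $\mathcal E$ is closed, $\nu\in\mathcal E$. By Lemma \ref{closed}(2), the space $X_\nu\simeq Y$ embeds into $Z\oplus\ell_2$.
\end{proof}

\section{Column rigid spaces}\label{section:rigid}

Let $X$ have a normalized $1$-unconditional basis $(e_t)$, and let $(C_r)_{r\in\N}$ be a partition of $\N$ into infinite sets, which we call \textit{columns}. We denote by $Q_r$ the coordinate projection associated with $\bigcup_{s>r}C_s$. A normalized block sequence $(x_k)$ is \textit{escaping} if, for every $r$, we have $x_k\in Q_rX$ for all large $k$. An operator $S:X\to X$ has \textit{zero diagonal} if $e_t^*(Se_t)=0$ for all $t$.

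\begin{definition}\label{defrigid}
The space $X$, with this basis and partition, is \textit{column rigid} if:
\begin{enumerate}
\item[(R1)] the basis has Hilbertian tails;
\item[(R2)] $X_{C_r}\simeq\ell_2$ for every $r$;
\item[(R3)] $\lim_r\norm{RQ_r}=0$ for every operator $R:X\to\ell_2$;
\item[(R4)] no operator on $X$ with zero diagonal is bounded below on the span of an escaping sequence.
\end{enumerate}
\end{definition}

For the rest of the section, $X$ is column rigid. By (R3) it is not Hilbertian. By (R2), the spaces $(\Id-Q_r)X$ are Hilbertian and $X\simeq X\oplus\ell_2$.

We say that an operator on $X$ is \textit{bounded below at infinity} if it is bounded below on some $Q_rX$.

\begin{lemma}\label{perturb}
If $T$ is bounded below at infinity and $S$ has zero diagonal, then $T+S$ is bounded below at infinity.
\end{lemma}

\begin{proof}
Let $\norm{Tx}\geq c\norm{x}$ on $Q_rX$, with $c>0$, and suppose that the conclusion fails. Every finite subset of $\N$ is covered by finitely many columns, so we can choose inductively an escaping sequence $(x_k)$ in $Q_rX$ with $\norm{(T+S)x_k}\leq c2^{-k-1}$. By unconditionality, $T+S$ has norm at most $c/2$ on its span. Then $S$ is bounded below there, which contradicts (R4).
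\end{proof}

The next lemma is a Fredholm alternative in which finite unions of columns play the role of finite-dimensional spaces. For an operator $T$ on $X$, put
$$\omega(T)=\lim_r\norm{TQ_r}=\inf_r\norm{TQ_r}.$$

\begin{lemma}\label{fredholm}
If $T$ is bounded below at infinity, there is an operator $B$ on $X$ such that $\omega(TB-\Id)=0$.
\end{lemma}

\begin{proof}
Let $A,B$ be operators on $X$ and $s\in\N$. By (R2) and (R3) we have $\omega((\Id-Q_s)B)=0$. Therefore
$$\omega(B)=\omega(Q_sB),\qquad \omega(AB)=\omega(AQ_sB)\leq\norm{AQ_s}\,\omega(B).$$
It follows that the seminorm $\omega$ is submultiplicative and that
\begin{equation}\label{lower}
\omega(AB)\geq c\,\omega(B)\quad\text{whenever }\norm{Ax}\geq c\norm{x}\text{ on some }Q_sX.
\end{equation}
Thus $\cJ=\{A:\omega(A)=0\}$ is a closed two-sided ideal in the algebra $\mathcal L(X)$ of operators on $X$. Since $A(\Id-Q_r)\in\cJ$ for all $A$ and $r$, the norm of the unital Banach algebra $\mathcal L(X)/\cJ$ is the one induced by $\omega$.

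Let $D$ be the diagonal part of $T$, which is bounded by unconditionality. Put $S=T-D$ and $T_\theta=D+\theta S$ for $\theta\in[0,1]$. By Lemma \ref{perturb}, every $T_\theta$ is bounded below at infinity. Let $\Theta$ be the set of those $\theta$ for which $T_\theta$ is invertible modulo $\cJ$. It is open in $[0,1]$. It contains $0$, because the entries of $D$ are bounded away from zero outside finitely many columns.

To see that $\Theta$ is closed, let $\theta_n\in\Theta$ converge to $\theta$, and let $B_n$ be an inverse of $T_{\theta_n}$ modulo $\cJ$. By \eqref{lower} there is $c>0$ such that, for all $n$,
$$c\,\omega(B_n)\leq\omega(T_\theta B_n)\leq1+|\theta-\theta_n|\norm{S}\omega(B_n).$$
So $(\omega(B_n))$ is bounded. For large $n$ we get $\omega(T_\theta-T_{\theta_n})\,\omega(B_n)<1$, and hence $\theta\in\Theta$. By connectedness $1\in\Theta$, which proves the lemma.
\end{proof}

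\begin{theorem}\label{criterion}
Every column rigid space is determined by its finite-dimensional subspaces.
\end{theorem}

\begin{proof}
Let $Y$ be a separable Banach space with the same finite-dimensional subspaces as $X$. By Proposition \ref{localglobal}, $Y$ embeds into $X\oplus\ell_2\simeq X$, so we may assume that $Y\subset X$. We apply the proposition again, now with $Z=Y$, and obtain operators $T:X\to Y$ and $R:X\to\ell_2$ such that
$$\norm{x}\leq\norm{Tx}+\norm{Rx}\qquad(x\in X).$$
By (R3), $T$ is bounded below at infinity as an operator on $X$. By Lemma \ref{fredholm} we can write $TB=\Id+G$ with $\omega(G)=0$. Choose $r$ with $\norm{GQ_r}<1$ and put $U=(\Id+GQ_r)^{-1}$. Then
$$TBU=\Id+G(\Id-Q_r)U.$$
Let $q:X\to X/Y$ be the quotient map. Since $qT=0$, we have $q=-qG(\Id-Q_r)U$. Thus $qG$ maps the Hilbertian space $H=(\Id-Q_r)X$ onto $X/Y$, and so $qG|_H$ has a bounded linear right inverse $L_0:X/Y\to H$. Consequently $X/Y$ is Hilbertian and $L=GL_0$ is a right inverse of $q$. Then $\pi=\Id-Lq$ is a projection onto $Y$, and
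$$X\simeq Y\oplus X/Y.$$

It remains to absorb $X/Y$. Since this space embeds into $\ell_2$, (R3) gives $s$ with $\norm{LqQ_s}<1$. Put $C=C_{s+1}$. The operator
$$P_C\pi|_{X_C}=\Id_{X_C}-P_CLq|_{X_C}$$
is invertible on $X_C$ and factors through $Y$. Hence $Y$ contains a complemented copy of $X_C\simeq\ell_2$, say $Y\simeq Y_0\oplus\ell_2$. We conclude that
$$X\simeq Y_0\oplus\ell_2\oplus X/Y\simeq Y_0\oplus\ell_2\simeq Y.$$
\end{proof}

We will also need to distinguish coordinate subspaces of $X$.

\begin{lemma}\label{distinct}
If $A,B\subset\N$ and $A\setminus B$ meets infinitely many columns, then $X_A$ does not embed into $X_B$.
\end{lemma}

\begin{proof}
If $U:X_A\to X_B$ were an embedding, then $UP_{A\setminus B}$ would have zero diagonal and would be bounded below on $X_{A\setminus B}$. This subspace contains an escaping sequence of basis vectors, contrary to (R4).
\end{proof}

\section{Construction of a column rigid space}\label{section:construction}

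\subsection{The norm}

Fix a partition $(C_r)_{r\in\N}$ of $\N$ into infinite sets, and put
$$m_j=2^{2^j}\quad(j\geq0),\qquad n_0=1,\qquad n_j=2^{j+2}n_{j-1}\quad(j\geq1).$$
Thus $m_0=2$ and $m_{j+1}=m_j^2$. Consider the countable set of all tuples $(j,A_1,\ldots,A_d)$, where $j\geq1$ is odd, $d\geq0$ and the $A_i$ are finite subsets of $\N$. Fix an injection $\sigma$ of this set into the even integers such that $\sigma(j,A_1,\ldots,A_d)>j$.

Let $c_{00}^+$ be the positive cone of $c_{00}$ and put $\pair{f}{u}=\sum_tf(t)u(t)$. A finite family $\cF$ of non-zero elements of $c_{00}^+$ is \textit{$n$-allowable} if their supports are pairwise disjoint and
$$\{\min\supp f:f\in\cF\}\in\cS_n.$$
We denote by $\Sigma\cF$ the sum of its members.

The norming set $W$ will consist of non-zero elements of $c_{00}^+$, each one labelled with an \textit{index} in $\{0,1,2,\ldots\}\cup\{\infty\}$. The same function may occur with several labels. For odd $j$, a family of labelled functions is \textit{$j$-special} if it can be written as $(f_i)_{i\in F}$, with $F\subset\N$ finite, and there is a sequence $(A_i)_{i\in\N}$ of finite sets such that, for every $i\in F$,
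$$\supp f_i\subset A_i\quad\text{and}\quad f_i\text{ has index }\sigma(j,A_1,\ldots,A_{i-1}).$$
Let $W$ be the smallest set satisfying the following rules:
\begin{enumerate}
\item[(W1)] If $A$ is a non-empty finite subset of a column, then its indicator function belongs to $W$, with index $\infty$.
\item[(W2)] If $j\geq0$ is even and $\cF\subset W$ is non-empty and $n_j$-allowable, then $m_j^{-1}\Sigma\cF\in W$, with index $j$.
\item[(W3)] If $j$ is odd and $\cF\subset W$ is non-empty, $n_j$-allowable and $j$-special, then $m_j^{-1}\Sigma\cF\in W$, with index $j$.
\end{enumerate}
For each element of finite index we fix a family $\cF$ as in (W2) or (W3), and we call its members the \textit{components} of that element. From now on all allowable families are contained in $W$. For $u\in c_{00}^+$ and $n\geq0$, put
$$\rho_n(u)=\sup\{\pair{\Sigma\cF}{u}:\cF\text{ is }n\text{-allowable}\},\qquad \rho(u)=\rho_0(u)=\sup_{f\in W}\pair{f}{u}.$$
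These quantities are sublinear and increasing in $u$, and they increase with $n$. We define $\mathfrak X$ as the completion of $c_{00}$ under the norm
$$\norm{x}=\rho(x^2)^{1/2}=\sup_{f\in W}\Bigl(\sum_tf(t)x(t)^2\Bigr)^{1/2}.$$

By induction, every $f\in W$ takes values in $[0,1]$, and $f\leq1/m_j$ if it has finite index $j$. Also by induction, using (S1) and (S2), every non-zero restriction of $f$ to a subset of $\N$ belongs to $W$ with the same index. The unit vectors form a normalized $1$-unconditional basis of $\mathfrak X$. By (W1), each column spans an isometric copy of $\ell_2$, so (R2) holds.

\begin{lemma}\label{tails}
The basis of $\mathfrak X$ has Hilbertian tails.
\end{lemma}

\begin{proof}
If $y_1,\ldots,y_k$ are disjointly supported in $\{t>N\}$ and $k\leq N$, then
\begin{equation}\label{disjoint}
\Bigl\Vert\sum_sy_s\Bigr\Vert^2\leq\sum_s\norm{y_s}^2\leq2\Bigl\Vert\sum_sy_s\Bigr\Vert^2.
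\end{equation}
The first inequality is the subadditivity of $\rho$. For the second one, apply (W2) with $j=0$ to elements of $W$ supported in the supports of the $y_s$.

We now use the usual approximation by disjoint vectors (cf. \cite{joh}). Given $m$, put $\delta=1/(6m^2)$ and $N=(12m^2)^m$. Let $E\subset\mathfrak X_{\{t>N\}}$ have an Auerbach basis $x_1,\ldots,x_d$, with $d\leq m$, and put $w=\sum_i|x_i|$. Divide $[-1,1]^d$ into at most $N$ cubes of side $\delta$. Partition $\supp w$ into sets $B_1,\ldots,B_k$, $k\leq N$, according to the cube containing $(x_i(t)/w(t))_{i\leq d}$. There are vectors $\tilde x_i$ in the span of the $P_{B_s}w$ such that $|x_i-\tilde x_i|\leq\delta w$. The linear map $x\mapsto\tilde x$ which they define on $E$ satisfies
$$\norm{x-\tilde x}\leq m^2\delta\norm{x}=\norm{x}/6.$$
Each $P_{B_s}\tilde x$ is a multiple of $P_{B_s}w$, so $|x|_E=\frac65\bigl(\sum_s\norm{P_{B_s}\tilde x}^2\bigr)^{1/2}$ is a Euclidean norm on $E$. By \eqref{disjoint}, $\norm{x}\leq|x|_E\leq\frac75\sqrt2\norm{x}\leq2\norm{x}$.
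\end{proof}

\subsection{The main estimates}

We first collect the combinatorial facts about allowable families that we will use.

\begin{lemma}\label{basic}
Let $\cF$ be an $n$-allowable family.
\begin{enumerate}
\item If some members of $\cF$ of index at most $j<\infty$ are replaced by their components, the resulting family is $(n+n_j)$-allowable.
\item $\pair{\Sigma\cF}{u}\leq2^n\rho(u)$ for all $u\in c_{00}^+$. Thus $\rho_n\leq2^n\rho$.
\item For integers $j\geq1$ and $r\geq0$ there is an $(n+rn_{j-1})$-allowable family, partitioned into $\cF'$ and $\cF''$, such that all members of $\cF''$ have index at least $j$ and
$$\Sigma\cF\leq2^{-r}\Sigma\cF'+\Sigma\cF''.$$
\item Let $(a_k)_{k\in F}$ be an $(n',\eps)$-average for $(I_k)$, with $n'>n$, and let $G\subset F$. If there are distinct $g_k\in\cF$, $k\in G$, such that $\supp g_k$ meets $I_k$, then $\sum_{k\in G}a_k<\eps$.
\end{enumerate}
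\end{lemma}

\begin{proof}
Assertion (1) follows from (S3).

For (2), we check by induction that $2^{-n}\Sigma\cF\in W$ if $\cF$ is non-empty. An $(n+1)$-allowable family splits into $d$ non-empty $n$-allowable families, where $d$ is at most the least point of the supports. Their sums, multiplied by $2^{-n}$, form a $1$-allowable family, and (W2) applies with $j=0$.

For (3), start with $\cF'=\cF$ and $\cF''$ empty. To pass from $r$ to $r+1$, move to $\cF''$ the members of $\cF'$ of index at least $j$, and replace the other members of $\cF'$ by their components. The conclusion follows from (1), since every $m_i$ is at least $2$.

In (4) we have $\min\supp g_k\leq\max I_k$. So $\{\max I_k:k\in G\}\in\cS_n\subset\cS_{n'-1}$ by (S1) and (S2).
\end{proof}

\begin{lemma}\label{james}
For every block sequence $(x_k)$ in $\mathfrak X$ and every $n\in\N$ there is $y$ in its linear span with $\norm{y}=1$ and $\rho_n(y^2)\leq6$.
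\end{lemma}

\begin{proof}
We may assume that $(x_k)$ is normalized. Let $(y_k)$ be any normalized block sequence of $(x_k)$, and let $I_k$ be the smallest interval containing $\supp y_k$. Take an $(n+1,2^{-n})$-average $(a_k)_{k\in F}$ for $(I_k)$ and put
\begin{equation}\label{avvector}
y=\sum_{k\in F}\sqrt{a_k}\,y_k,\qquad\text{so that}\qquad y^2=\sum_{k\in F}a_ky_k^2.
\end{equation}
We claim that $\rho_n(y^2)\leq3$. Let $\cF$ be $n$-allowable, and let $G$ be the set of those $k\in F$ such that $\min\supp f\in I_k$ for some $f\in\cF$. By Lemma \ref{basic}(2) and (4), the indices in $G$ contribute at most $1$ to $\pair{\Sigma\cF}{y^2}$. If $k\notin G$, the members of $\cF$ whose supports meet $I_k$ start at distinct points before $\min I_k$. Their restrictions to $I_k$ therefore form a $1$-allowable family, and $\pair{\Sigma\cF}{y_k^2}\leq2$. This proves the claim.

It is then enough to find a vector of the form \eqref{avvector} with norm at least $1/\sqrt2$. Suppose that there is none. Starting from $(x_k)$, form a sequence of successive vectors of the form \eqref{avvector}, normalize them, and repeat the process. By (S3), after $r$ steps we obtain a unit vector $y$ such that
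$$y^2=\sum_{k\in F}b_kx_k^2,\qquad b_k>0,\qquad\sum_{k\in F}b_k\geq2^r,$$
and $\{\min\supp x_k:k\in F\}\in\cS_{r(n+1)}$. Choose $j$ even and so large that $r=2^j+1$ satisfies $r(n+1)\leq n_j$. Applying (W2) to elements of $W$ supported in the sets $\supp x_k$, we get
$$1=\rho(y^2)\geq m_j^{-1}\sum_{k\in F}b_k\geq2,$$
a contradiction.
\end{proof}

Let $I_1<I_2<\cdots$ be finite intervals and let $u_k\in c_{00}^+$ be supported in $I_k$. We say that $(u_k)$ is \textit{flat} if:
\begin{enumerate}
\item[(F1)] for every $n$ we have $\rho_n(u_k)\leq1$ for all large $k$;
\item[(F2)] every column meets only finitely many of the sets $\supp u_k$.
\end{enumerate}

\begin{lemma}\label{exact}
Let $(u_k)$ be flat and $j\geq1$. There are a finite set $F$, with $\min F$ arbitrarily large, and positive numbers $(a_k)_{k\in F}$ with sum $1$, such that $\{\min I_k:k\in F\}\in\cS_{n_j}$ and the vector $z=m_j\sum_{k\in F}a_ku_k$ satisfies:
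\begin{enumerate}
\item $\rho_{3n_{j-1}}(z)\leq4$;
\item $\pair{\Sigma\cF}{z}\leq3/m_j$ for every $3n_{j-1}$-allowable family $\cF$ whose members have indices greater than $j$, the index $\infty$ being allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence, starting as late as we wish, such that no column meets the supports of two different terms, and such that there are integers $j<h_1<h_2<\cdots$ with
\begin{equation}\label{ris}
\rho_{n_{h_k}}(u_k)\leq1,\qquad m_{h_k}\sum_tu_k(t)\leq m_{h_{k+1}}.
\end{equation}
This is done by choosing $h_1,u_1,h_2,u_2,\ldots$ in this order. Let $(a_k)_{k\in F}$ be an $(n_j,m_j^{-2})$-average for the corresponding intervals.

Let $l\in\{j,j+1\}$ and let $\cF$ be an $(n_j-1)$-allowable family whose members have indices at least $l$. We claim that
\begin{equation}\label{core}
\pair{\Sigma\cF}{z}\leq m_j\Bigl(\frac2{m_l}+\frac1{m_j^2}\Bigr).
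\end{equation}
For each $k\in F$ we split $\cF$ into three parts.

First, take the members of index less than $h_k$. Their components form an $n_{h_k}$-allowable family, since $n_j+n_{h_k-1}\leq n_{h_k}$. By \eqref{ris}, these members contribute at most $1/m_l$ to $\pair{\Sigma\cF}{u_k}$.

Second, take the members of finite index at least $h_{k+1}$. They are disjointly supported and bounded by $1/m_{h_{k+1}}$. By \eqref{ris}, they contribute at most $1/m_{h_k}\leq1/m_l$.

Third, let $\cF_k$ consist of the remaining members, whose index is $\infty$ or lies in $[h_k,h_{k+1})$. By \eqref{ris} they contribute at most $1$. Let $G$ be the set of those $k$ for which this contribution is not zero, and for $k\in G$ choose $g_k\in\cF_k$ with $\pair{g_k}{u_k}>0$. The $g_k$ are distinct. Indeed, a finite index lies in at most one interval $[h_k,h_{k+1})$, and an element of index $\infty$ is supported in a single column. Lemma \ref{basic}(4) gives $\sum_{k\in G}a_k<m_j^{-2}$. Adding the three contributions with weights $m_ja_k$ proves \eqref{core}.

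Assertion (2) follows from \eqref{core} with $l=j+1$. For (1), let $\cF$ be any $3n_{j-1}$-allowable family. Lemma \ref{basic}(3) with $r=2^j$ gives
$$\Sigma\cF\leq m_j^{-1}\Sigma\cF'+\Sigma\cF'',$$
where $\cF'\cup\cF''$ is $(n_j-1)$-allowable because $(3+2^j)n_{j-1}<n_j$. We have $\pair{\Sigma\cF'}{z}\leq m_j$ by \eqref{ris}, and $\pair{\Sigma\cF''}{z}\leq3$ by \eqref{core} with $l=j$. Hence $\pair{\Sigma\cF}{z}\leq4$.
\end{proof}

The special families are used in the following estimate, which is the source of the rigidity of $\mathfrak X$.

\begin{proposition}\label{nodomination}
Let $(u_k)$ be flat, with intervals $(I_k)$, and let $\gamma>0$. Let $v_k\in c_{00}^+$ be supported in $I_k\setminus\supp u_k$, with $\rho(v_k)>\gamma$. Then for every odd $j$ there is $(\beta_k)\in c_{00}^+$ such that
$$\rho\Bigl(\sum_k\beta_ku_k\Bigr)\leq\frac{15}{m_j^2}\qquad\text{and}\qquad\rho\Bigl(\sum_k\beta_kv_k\Bigr)\geq\frac{\gamma}{m_j}.$$
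\end{proposition}

\begin{proof}
Choose $f_k\in W$ with $\supp f_k\subset\supp v_k$ and $\pair{f_k}{v_k}>\gamma$. We define finite sets $F_1<F_2<\cdots$ and $A_1,A_2,\ldots$ recursively. At step $i$, put $j_i=\sigma(j,A_1,\ldots,A_{i-1})$, and take $(a_k)_{k\in F_i}$ as in Lemma \ref{exact} for the integer $j_i$. Then put
$$z_i=m_{j_i}\sum_{k\in F_i}a_ku_k,\qquad z_i'=m_{j_i}\sum_{k\in F_i}a_kv_k,\qquad\varphi_i=\frac1{m_{j_i}}\sum_{k\in F_i}f_k,$$
and $A_i=\supp\varphi_i$. The integers $j_i$ are even, distinct and greater than $j$. By (S2) and (W2), $\varphi_i\in W$ with index $j_i$. Moreover, $\pair{\varphi_i}{z_i'}\geq\gamma$ and
\begin{equation}\label{vanish}
z_i\text{ vanishes on }A_i.
\end{equation}

Let $J_i$ be the smallest interval containing all the $I_k$ with $k\in F_i$. Take an $(n_j,m_j^{-2})$-average $(b_i)_{i\in F}$ for $(J_i)$. Put $\beta_k=b_im_{j_i}a_k$ for $i\in F$ and $k\in F_i$, and $\beta_k=0$ otherwise. The two vectors in the statement are then
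$$u=\sum_{i\in F}b_iz_i,\qquad v=\sum_{i\in F}b_iz_i'.$$
The family $(\varphi_i)_{i\in F}$ is $n_j$-allowable and $j$-special, so (W3) gives $\rho(v)\geq\gamma/m_j$.

To estimate $\rho(u)$, fix $f\in W$. Lemma \ref{basic}(3), applied to $\{f\}$ with $r=2^{j+1}$, gives
$$f\leq m_j^{-2}\Sigma\cF'+\Sigma\cF'',$$
where $\cF'\cup\cF''$ is $(n_j/2)$-allowable and the members of $\cF''$ have index at least $j$. Since $n_j\leq n_{j_i-1}$ for all $i$, Lemma \ref{exact}(1) yields
\begin{equation}\label{firstpart}
m_j^{-2}\pair{\Sigma\cF'}{u}\leq4/m_j^2.
\end{equation}

Let $\cH$ be obtained from $\cF''$ by replacing each member of index $j$ by its components. Then $\Sigma\cF''\leq\Sigma\cH$, the family $\cH$ is $2n_j$-allowable, and all its members have index greater than $j$. For each $i\in F$ we split $\cH$ into three parts.

The members of index less than $j_i$ have components forming a $3n_{j_i-1}$-allowable family. By Lemma \ref{exact}(1), they contribute at most $4/m_{j+1}=4/m_j^2$ to $\pair{\Sigma\cH}{z_i}$.

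By Lemma \ref{exact}(2), the members of index greater than $j_i$ contribute at most $3/m_{j_i}\leq3/m_j^2$.

The members of index $j_i$ contribute at most $4$, by Lemma \ref{exact}(1). Let $G$ be the set of those $i\in F$ for which this contribution is not zero. For $i\in G$, choose $\psi_i\in\cH$ of index $j_i$ with $\pair{\psi_i}{z_i}>0$. Let $g_i\in\cF''$ be the element from which $\psi_i$ arose. Its support meets $J_i$.

We claim that the $g_i$ are distinct. Suppose that $g_i=g_{i'}$ with $i<i'$. Since $j_i\neq j_{i'}$, this element has index $j$, and $\psi_i,\psi_{i'}$ are two of its components. Let $(A_s')$ be a sequence of sets witnessing that its components form a $j$-special family. By the injectivity of $\sigma$, the components $\psi_i$ and $\psi_{i'}$ occupy positions $i$ and $i'$ in that family, and $A_s'=A_s$ for all $s<i'$. In particular $\supp\psi_i\subset A_i'=A_i$. By \eqref{vanish} we get $\pair{\psi_i}{z_i}=0$, a contradiction.

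Lemma \ref{basic}(4), applied to $\cF''$, now gives $\sum_{i\in G}b_i<m_j^{-2}$. Therefore
$$\pair{\Sigma\cF''}{u}\leq\frac{4+3+4}{m_j^2}.$$
Together with \eqref{firstpart}, this shows that $\pair{f}{u}\leq15/m_j^2$.
\end{proof}

\subsection{Operators on \texorpdfstring{$\mathfrak X$}{X}}

We can now verify the two remaining conditions of Definition \ref{defrigid}.

\begin{proposition}\label{isrigid}
The space $\mathfrak X$ is column rigid.
\end{proposition}

\begin{proof}
We already know (R1) and (R2). In particular, normalized block sequences are weakly null. By Lemma \ref{james}, every escaping sequence $(x_k)$ has a normalized block sequence $(y_k)$ with $\rho_k(y_k^2)\leq6$ for all $k$. This sequence is again escaping, so $(y_k^2/6)$ is flat.

Suppose that (R3) fails for an operator $R$. Then there is an escaping sequence $(x_k)$ with $\inf_k\norm{Rx_k}>0$. Since $(Rx_k)$ is weakly null, we may pass to a subsequence and assume that it is equivalent to an orthonormal sequence. Hence there is $c>0$ such that
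$$\rho\Bigl(\sum_kb_kx_k^2\Bigr)=\Bigl\Vert\sum_k\sqrt{b_k}\,x_k\Bigr\Vert^2\geq c\sum_kb_k\qquad((b_k)\in c_{00}^+).$$
Take $(y_k)$ as above. Each $y_k^2$ is a non-negative combination of the $x_l^2$ whose coefficients have sum at least $1$. So $\rho\geq c$ on the convex hull of the $y_k^2$. However, for every $j\geq1$, Lemma \ref{exact}(1) gives a point of this convex hull at which $\rho\leq24/m_j$. This contradiction proves (R3).

Suppose now that (R4) fails. Then there are an operator $S$ with zero diagonal and $\delta>0$ such that $\norm{Sx}\geq\delta\norm{x}$ on the span of an escaping sequence $(x_k)$. Take $(y_k)$ as above. Since $(Sy_k)$ is weakly null, after passing to a subsequence there are finite intervals $I_1<I_2<\cdots$ with
$$\supp y_k\subset I_k,\qquad\norm{P_{I_k}Sy_k}>\delta/2.$$
As $S$ has zero diagonal, the mean of $P_{I_k\setminus B}SP_B$ over all subsets $B\subset I_k$ is $\frac14P_{I_k}SP_{I_k}$. So there is $B_k\subset I_k$ such that the vectors
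$$p_k=P_{B_k}y_k,\qquad q_k=P_{I_k\setminus B_k}Sp_k$$
satisfy $\norm{q_k}>\delta/8$. For $(\lambda_k)\in c_{00}$, averaging over independent signs $\eps_k$ gives
$$\sum_k\lambda_kq_k=\mathbb E\Bigl[\Bigl(\sum_k\eps_kP_{I_k\setminus B_k}\Bigr)S\Bigl(\sum_l\eps_l\lambda_lp_l\Bigr)\Bigr],$$
where all sums run over the support of $(\lambda_k)$. By unconditionality,
\begin{equation}\label{domination}
\Bigl\Vert\sum_k\lambda_kq_k\Bigr\Vert\leq\norm{S}\Bigl\Vert\sum_k\lambda_kp_k\Bigr\Vert.
\end{equation}

The sequence $u_k=p_k^2/6$ is flat, because $u_k\leq y_k^2/6$. The vector $v_k=q_k^2$ is supported in $I_k\setminus\supp u_k$ and $\rho(v_k)>\delta^2/64$. Apply Proposition \ref{nodomination} and take $\lambda_k=\sqrt{\beta_k}$ in \eqref{domination}. For every odd $j$ we obtain
$$\frac{\delta^2}{64m_j}\leq\frac{90\norm{S}^2}{m_j^2},$$
which is false for large $j$. This proves (R4).
\end{proof}

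\begin{theorem}\label{main}
There are continuum many pairwise non-isomorphic, non-Hilbertian separable Banach spaces which are determined by their finite-dimensional subspaces. They are reflexive and have unconditional bases.
\end{theorem}

\begin{proof}
For an infinite set $M\subset\N$, put $A(M)=\bigcup_{r\in M}C_r$. The space $\mathfrak X_{A(M)}$, with the inherited basis and columns, is column rigid. Indeed, (R1) and (R2) are clear, while (R3) and (R4) follow from Proposition \ref{isrigid} by composing operators with $P_{A(M)}$. So this space is reflexive and non-Hilbertian, and it is determined by its finite-dimensional subspaces by Theorem \ref{criterion}. By Lemma \ref{distinct}, $\mathfrak X_{A(M)}\simeq\mathfrak X_{A(M')}$ is only possible if $M\mathbin{\triangle}M'$ is finite. This gives continuum many isomorphism types.
\end{proof}

The theorem has a non-linear consequence. A map $f:Y\to Z$ is a \textit{coarse Lipschitz embedding} if there are $a\geq1$ and $b\geq0$ such that
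$$a^{-1}\norm{x-y}-b\leq\norm{f(x)-f(y)}\leq a\norm{x-y}+b\qquad(x,y\in Y).$$
In this situation $Y$ is crudely finitely representable in $Z$, by the coarse form of Ribe's theorem (see \cite[Chapter 14]{ak}).

\begin{corollary}
Let $Y$ be a Banach space. If there are coarse Lipschitz embeddings of $Y$ into $\mathfrak X$ and of $\mathfrak X$ into $Y$, then $Y\simeq\mathfrak X$.
\end{corollary}

\begin{proof}
A non-separable Banach space contains uncountable sets with arbitrarily large separation, so it has no coarse Lipschitz embedding into $\mathfrak X$. Thus $Y$ is separable, and it has the same finite-dimensional subspaces as $\mathfrak X$ by Ribe's theorem.
\end{proof}

\section{Complexity of the isomorphism classes}\label{section:complexity}

Theorem \ref{criterion} replaces the existence of an isomorphism by countably many finite-dimensional conditions. This allows us to compute the exact complexity of the classes involved.

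\begin{theorem}\label{complexity}
If $X$ is column rigid, then $\iso{X}$ is $G_{\delta\sigma}$-complete in $\cB$.
\end{theorem}

\begin{proof}
For normed spaces $E$ and $Z$, with $E$ finite-dimensional, let $c(E,Z)$ be the infimum of $\norm{J}\norm{J^{-1}}$ over all linear embeddings $J$ of $E$ into $Z$. Put $E_m=X_{\{1,\ldots,m\}}$. Since convergence in $\cB$ is uniform on bounded subsets of each $\R^n$, the function $\mu\mapsto c((\R^m,\mu),X)$ is continuous. The function $\mu\mapsto c(E_m,(c_{00},\mu))$ is an infimum of continuous functions. Hence
$$O_{\lambda,m}=\bigl\{\mu\in\cB:c((\R^m,\mu),X)<\lambda\text{ and }c(E_m,(c_{00},\mu))<\lambda\bigr\}$$
is open. By Theorem \ref{criterion} and the principle of small perturbations,
$$\iso{X}=\bigcup_{\lambda\in\N}\bigcap_{m\in\N}O_{\lambda,m}.$$
Thus $\iso{X}$ is $G_{\delta\sigma}$.

For completeness of the class, we use that
$$\Lambda=\{\alpha\in\N^\N:\alpha(k)\text{ does not tend to }\infty\}$$
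is $G_{\delta\sigma}$-complete \cite[Section 23.A]{kech}. Let $\Gamma=\{\min C_r:r\in\N\}$ and let $(t_k)$ be the increasing enumeration of $\N\setminus\Gamma$. Given $\alpha\in\N^\N$, define $s_k$ recursively as the $\alpha(k)$-th element of $\Gamma\setminus\{s_1,\ldots,s_{k-1}\}$. Put $\Gamma_\alpha=\Gamma\setminus\{s_k:k\in\N\}$ and
$$\mu_\alpha(v)=\Bigl\Vert\sum_k\bigl(v(2k-1)e_{t_k}+v(2k)e_{s_k}\bigr)\Bigr\Vert\qquad(v\in c_{00}).$$
The map $\alpha\mapsto\mu_\alpha\in\cB$ is continuous, and $X_{\mu_\alpha}$ is isometric to $X_{\N\setminus\Gamma_\alpha}$.

If $\alpha\in\Lambda$, it takes some value $m$ infinitely often. Then $\Gamma_\alpha$ has fewer than $m$ elements, since otherwise infinitely many of the distinct integers $s_k$ would be bounded by its $m$-th element. The space $X_{\N\setminus\Gamma_\alpha}$ has finite codimension in $X$ and contains a complemented copy of $\ell_2$, so it is isomorphic to $X$.

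If $\alpha\notin\Lambda$, then for each $m$ there is a step after which the first $m$ remaining elements of $\Gamma$ are never chosen. So $\Gamma_\alpha$ is infinite, and $X_{\N\setminus\Gamma_\alpha}\not\simeq X$ by Lemma \ref{distinct}. Therefore $\mu_\alpha\in\iso{X}$ if and only if $\alpha\in\Lambda$.
\end{proof}

By \cite{cddk2}, a non-Hilbertian space never has an $F_\sigma$ isomorphism class. The next proposition excludes the other class of the second level. Hence the third level, attained in Theorem \ref{complexity}, is the lowest possible one for a non-Hilbertian space.

\begin{proposition}
No separable infinite-dimensional Banach space has a $G_\delta$ isomorphism class in $\cB$.
\end{proposition}

\begin{proof}
Suppose that $\iso{Z}=\bigcap_nO_n$ with $O_n$ open, and fix $p\in\{1,2\}$. Using a Markushevich basis of $Z$, choose $\mu_1\in\iso{Z}$ for which the coordinate functionals of $c_{00}$ are continuous. We construct norms $\mu_n$ equivalent to $\mu_1$ and integers $k_1<k_2<\cdots$.

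Given $\mu_n$, which belongs to $O_n$, choose $k_n$ so large that every element of $\cB$ agreeing with $\mu_n$ on $\R^{k_n}$ belongs to $O_n$. Define
$$\mu_{n+1}(v)=\bigl(\mu_n(v')^p+\mu_n(v-v')^p\bigr)^{1/p},$$
where $v'$ consists of the first $k_n$ coordinates of $v$. This norm is equivalent to $\mu_n$ and agrees with it on $\R^{k_n}$.

Let $\nu\in\cB$ be the norm which agrees with $\mu_n$ on $\R^{k_n}$ for all $n$. Then $\nu\in\bigcap_nO_n$, and $X_\nu$ is an $\ell_p$-sum of infinitely many non-zero finite-dimensional spaces. For $p=2$ this shows that $Z$ is reflexive, and for $p=1$ that it is not.
\end{proof}

\section{Comments and open questions}

The condition of Hilbertian tails is what makes Proposition \ref{localglobal} work, and all our examples satisfy it. We do not know whether every space determined by its finite-dimensional subspaces is asymptotically Hilbertian. A positive answer would be a natural corrected form of the conjecture of Johnson, Lindenstrauss and Schechtman.

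Our examples also depend on the lack of symmetry expressed by (R4). It would be interesting to know whether the conjecture holds for spaces which are isomorphic to their squares, or for spaces with a symmetric basis.

Finally, by Theorem \ref{complexity} the characterization of $\ell_2$ in \cite{cddk2} does not extend from $F_\sigma$ to $G_{\delta\sigma}$ classes. None of the classes in that theorem is $F_{\sigma\delta}$, and we leave open whether $\ell_2$ is the only separable infinite-dimensional space with an $F_{\sigma\delta}$ isomorphism class.

\end{document}
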